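# A Hautus test for nonlinear distributed systems, and Gromov's conjecture on generic isometric immersions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a Hautus test for analytic nonlinear control systems governed by partial differential equations. The test is a rank condition on the principal symbol at a single jet. A system that passes it is locally exactly controllable along generic trajectories if and only if it has no local conservation law. If it has finitely many conservation laws, they are the only obstruction to steering, and nearby trajectories can be patched in the sense of Willems. In one space dimension we identify the only further obstruction allowed by Shankar's rank condition: a Lax pair. We also prove Gromov's conjecture that the metric-inducing operator is open on an open dense set of maps $M^n\to\mathbb R^q$ whenever $q>n(n+1)/2$.

## 1. Introduction

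### 1.1 Previous results

Consider a linear constant-coefficient system $P(\partial)w=0$ of full row rank. Building on [PS], Shankar [Sh] proved that its trajectories can be patched if and only if the *cancellation variety*, where $P(\xi)$ drops rank, has codimension at least two. He deduced that generic strictly underdetermined systems are controllable.

Beyond constant coefficients, the best results I know are the following.

* Gromov [G1, §2.3.8] proved that a generic underdetermined linear operator has a right inverse that is a differential operator. This does not cover the linearizations of a given nonlinear system, whose coefficients are constrained.
* Isett, Mao, Oh and Tao [IMOT] invert linear operators modulo a finite-dimensional cokernel, with control of supports, when the principal symbol has full rank at all complex $\xi\ne0$.
* For analytic nonlinear *ordinary* differential equations, first integrals are the only obstruction to controllability along generic trajectories [SJ, So, Co].
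* For nonlinear PDE there is Pommaret's formal theory [Po]. Steering by means of differential right inverses has been carried out system by system, notably for Navier–Stokes [CL] and for $2\times2$ hyperbolic systems [ACO]. The latter paper identifies finding the inverse as the obstacle to treating larger systems.

Our main result is a PDE counterpart of the theorem for ordinary differential equations.

### 1.2 Setting

Let $x=(x_0,\dots,x_d)$, with $t=x_0$ and $n=d+1\ge2$. The multi-index $\alpha$ involves only spatial variables. Consider

$$F[w]:=\partial_ty-f\big(x,(\partial^\alpha y,\partial^\alpha u)_{|\alpha|\le\mu}\big)=0,\qquad w=(y,u)\in\mathbb R^\ell\times\mathbb R^m, \tag{1}$$

where $f$ is real analytic on a connected open set. A *trajectory* is a smooth solution. No well-posedness is assumed.

A formal solution at $x$ is freely determined by the spatial derivatives $y_\alpha$ of $y$ and all derivatives $u_\beta$ of $u$. We denote any of these coordinates by $z$. Let $E$ be the space of jets $(x,z)$ over the domain of $f$, with the product topology. Functions on $E$ always depend on finitely many coordinates. For a smooth $w$, write $jw(x)\in E$ for its jet and $a[w]=a\circ jw$.

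The total derivatives $D_i$ on $E$ are defined using $D_ty_\alpha=D^\alpha f$, and they commute. Let $\mathbb K$ be the fraction field of the analytic functions on $E$, and let $\mathcal D=\mathbb K[D_0,\dots,D_d]$. The linearization of (1) is the matrix over $\mathcal D$

$$L=(D_t-f_y,\,-f_u),\qquad f_y=\sum_\alpha\frac{\partial f}{\partial y_\alpha}D^\alpha,\quad f_u=\sum_\alpha\frac{\partial f}{\partial u_\alpha}D^\alpha .$$

**The test.** Give the $D_i$ positive integer weights. Take $P=L$, or more generally $P=LL_1$ for any matrix $L_1$ over $\mathcal D$. Choose integers $b_a,c_j$ such that $P_{aj}$ has weighted order at most $c_j-b_a$. Let $p_{aj}(\xi)$ be the symbol of the terms of exactly that order. At a jet $e$ where $p$ is defined, put

$$V(e)=\{\xi\in\mathbb C^n:\operatorname{rank}p(e,\xi)<\ell\}.$$

> **(H)** For some such choices and at one jet $e$, the variety $V(e)$ has codimension at least two and contains no linear subspace of codimension two.

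The first half of (H) is Shankar's condition. Codimension at least three implies both halves.

For example, (H) holds for $p=(\xi_0I-\sum_{i\ge1} A_i\xi_i,-B)$ with generic $A_i,B$ when $d,m\ge2$. Indeed, at each $\xi\ne0$ a rank drop imposes at least $m+1\geq3$ conditions on the coefficients.

**Conservation laws.** A *conservation law* on an open set $U\subset E$ is an identity

$$D_t\rho+\sum_{i\ge1}D_iJ_i=0$$

with $\rho(x,y_\alpha)$ and $J(x,y_\alpha,u_\alpha)$ analytic. Its *characteristic* is the variational derivative $\delta\rho/\delta y$. Let $r\in\{0,1,\dots,\infty\}$ be the supremum, over connected $U$, of the dimension of the real vector space of characteristics.

**Controllability.** Fix a trajectory $\bar w=(\bar y,\bar u)$ on a compact box $Q=[t_0,t_1]\times X$. A state or trajectory is *admissible* if it agrees with the reference one to infinite order over $\partial X$. Closeness always refers to the $C^\infty$ topology.

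The system is *locally controllable along $\bar w$ on $Q$* if, for every neighbourhood $\mathcal W$ of $\bar w$, any admissible states $y^0,y^1$ close enough to $\bar y(t_0),\bar y(t_1)$ are joined by an admissible trajectory in $\mathcal W$. The inputs act throughout $Q$, but there may be far fewer inputs than equations.

### 1.3 Results

**Theorem 1.** *Assume* (H). *There is a nonzero analytic function $h$ on $E$ with the following properties.*

**(a)** *If $r=0$, the system is locally controllable along every trajectory $\bar w$, on every box where $h[\bar w]$ has no zero.*

**(b)** *If $r>0$ and $h[\bar w](x)\ne0$, it is not locally controllable along $\bar w$ on any sufficiently small box containing $x$.*

**(c)** *If $r<\infty$, every point of $\{h\neq0\}$ has a neighbourhood $U$ carrying conserved densities $\rho_1,\dots,\rho_r$ with the following properties. Let $\bar w$ be a trajectory with $j\bar w(Q)\subset U$, and let $\mathcal W$ be any sufficiently small neighbourhood of $\bar w$.*

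* *Steering. Admissible states $y^0,y^1$ close enough to the reference states are joined by an admissible trajectory in $\mathcal W$ if and only if $I_j(t_0,y^0)=I_j(t_1,y^1)$ for all $j$, where*
$$I_j(t,y)=\int_{\{t\}\times X}\big(\rho_j[y]-\rho_j[\bar y]\big).$$
* *Patching. Let $K_1,K_2\subset\operatorname{int}Q$ be disjoint compact sets. For any trajectories $w_1,w_2$ on $Q$ close enough to $\bar w$, some trajectory in $\mathcal W$ equals $w_1$ near $K_1$ and $w_2$ near $K_2$.*

**(d)** *If $r<\infty$, the jets of analytic trajectories are dense in $E$.*

The algebraic core concerns the *adjoint module* $N$. This is the left $\mathcal D$-module with generators $\bar\lambda=(\bar\lambda_1,\dots,\bar\lambda_\ell)$ and relations $L^*\bar\lambda=0$, where $*$ denotes the formal adjoint. It vanishes exactly when $L$ has a right inverse over $\mathcal D$. Its dimension is the analogue of the rank defect of Kalman's matrix.

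**Theorem 2.** *Under* (H), $\dim_{\mathbb K}N=r$.

When $d=1$, (H) forces $V(e)$ to be empty. We therefore treat that dimension under Shankar's condition alone.

**Theorem 3.** *Let $d=1$, and suppose $V(e)\subset\{0\}$ at one jet. If $N=0$, the conclusion of Theorem 1(a) holds. Otherwise the conclusion of Theorem 1(b) holds, and the system has either a nontrivial conservation law or a Lax pair whose monodromy is a nonconstant conserved function of the state.*

For reaction–diffusion systems the criterion becomes explicit.

**Corollary 4.** *Let $d\ge3$ and consider $\partial_ty=A\Delta y+g(y)+Bu$, with $g$ analytic on a connected open set. Suppose the eigenvalues of $A$ have positive real parts and $(A,B)$ is a controllable pair. Fix $y_*$, and let the columns of a matrix $C$ span the same space as all the vectors $\partial_i\partial_jg(y)$. Then* (H) *holds, and the system is locally controllable along generic trajectories if and only if*

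$$\operatorname{rank}\big(\tau I-sA-g'(y_*),\ B,\ C\big)=\ell\qquad\text{for all }(\tau,s)\in\mathbb C^2 .$$

For example, a single common source controls any number of Allen–Cahn equations with distinct diffusivities along generic trajectories.

The last result concerns generic invertibility for the isometric immersion equations. Put $s_n=n(n+1)/2$.

**Theorem 5.** *Let $M$ be a smooth $n$-manifold and let $q>s_n$. The operator $\varphi\mapsto\varphi^*g_{\rm Eucl}$ is infinitesimally invertible, and hence open, on an open dense subset of $C^\infty(M,\mathbb R^q)$ in the strong Whitney topology.*

Here *infinitesimally invertible* means that the linearization has a differential right inverse whose coefficients depend smoothly on a finite jet of $\varphi$.

Gromov conjectured this openness statement in [G2]; see [DL, §1]. Nash's inversion requires $q\ge s_n+n$. The best general result I know is De Leo's [DL], for $q\ge s_n+n-\sqrt{n/2}+1/2$ and within the maps of full 2-rank. The recent theorem of Long [Lo], and the work of Yang and Wang as described there, concern the different question of local existence at $q=s_n$.

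## 2. A flat connection on the adjoint module

Along each trajectory the adjoint equation may have solutions. To turn these into conservation laws, we must make them local functions of the trajectory. We do so by differentiating them with respect to the jet coordinates.

### 2.1 Algebraic preliminaries

Filter $\mathcal D$ by weighted order, so that $\operatorname{gr}\mathcal D=\mathbb K[\xi]$. For a finitely generated module $M$, let $\operatorname{Char}M\subset\overline{\mathbb K}^{\,n}$ be the support of $\operatorname{gr}M$ for any good filtration. Let $\operatorname{codim}M$ be its codimension. In a short exact sequence, the characteristic variety of the middle term is the union of the other two. A module is *pure* if all its nonzero submodules have the same codimension.

We use three standard facts about positively filtered rings whose graded ring is a polynomial ring [Bj, Appendix IV, 4.15, 2.6 and 4.11].

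* **(F1)** $\operatorname{codim}M=\min\{i:\operatorname{Ext}^i_{\mathcal D}(M,\mathcal D)\ne0\}$.
* **(F2)** If $\operatorname{codim}M=c$, then $\operatorname{Ext}^c_{\mathcal D}(M,\mathcal D)$ is pure of codimension $c$.
* **(F3)** A pure module of codimension $c$ has a good filtration for which every associated prime of $\operatorname{gr}M$ has codimension $c$.

Failure of either half of (H) is a Zariski closed condition on the coefficients of $p$. For the first half, use semicontinuity of dimension at the vertex of the weighted cone $V(e)$. For the second, use completeness of the Grassmannian. Thus each half passes from one jet to the variety $V$ defined by $p$ over $\overline{\mathbb K}$.

Taking leading terms in $P^*\bar\lambda=0$ gives

$$\operatorname{Char}N\subset -V. \tag{2}$$

Let $T=\bigoplus_z\mathbb K\,\delta z$, and put $\delta a=\sum_z(\partial_za)\,\delta z$. Make $T$ a $\mathcal D$-module by setting $D_i\,\delta z=\delta(D_iz)$. Then $\delta$ commutes with the $D_i$, and we have an exact sequence

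$$0\to\mathcal D^{\ell}\xrightarrow{\ \cdot L\ }\mathcal D^{\ell+m}\to T\to0. \tag{3}$$

Injectivity follows by taking the highest power of $D_t$. Division by $D_t-f_y$ identifies the cokernel with $T$.

All tensor products below are over $\mathbb K$. On a tensor product of left modules, $D_i$ acts by the Leibniz rule.

### 2.2 The vanishing lemma

**Lemma 6.** *Let $\operatorname{codim}M\ge2$. Make $M^\vee=\operatorname{Ext}^2_{\mathcal D}(M,\mathcal D)$ a left module through the formal adjoint. For every left module $W$,*

$$\operatorname{Hom}_{\mathcal D}(M,W\otimes T)=0,\qquad \operatorname{Ext}^1_{\mathcal D}(M,W\otimes T)\cong\operatorname{Hom}_{\mathcal D}(N,M^\vee\otimes W).$$

*Proof.* The map $S\otimes v\mapsto S(v\otimes1)$ identifies the free module $\mathcal D\otimes_{\mathbb K}W$ with $W\otimes\mathcal D$. Indeed, it is an isomorphism on the graded spaces for the order filtration. Hence

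$$\operatorname{Ext}^i(M,W\otimes\mathcal D)=\operatorname{Ext}^i(M,\mathcal D)\otimes W.$$

By (F1), this vanishes for $i=0,1$.

Right multiplication by $D_i$ on $W\otimes\mathcal D$ corresponds to

$$S\otimes v\longmapsto SD_i\otimes v-S\otimes D_iv.$$

It therefore induces $-D_i$ on $M^\vee\otimes W$. More generally, right multiplication by any operator induces the action of its adjoint.

Tensor (3) with $W$ and take the long exact sequence. It gives the first assertion and identifies $\operatorname{Ext}^1(M,W\otimes T)$ with the kernel of $L^*$ on $(M^\vee\otimes W)^\ell$. That kernel is $\operatorname{Hom}(N,M^\vee\otimes W)$. ∎

**Lemma 7.** *Assume* (H). *Let $M$ be a quotient of $N$ that either has codimension at least three or is pure of codimension two. Then $\operatorname{Ext}^1_{\mathcal D}(M,M\otimes T)=0$.*

*Proof.* In the first case $M^\vee=0$, and Lemma 6 applies.

In the second case, use (F2) and (F3) to filter $M^\vee$ and $M$. The graded module of $M^\vee\otimes M$ is the $\mathbb K[\eta,\xi]$-module $\operatorname{gr}M^\vee\otimes\operatorname{gr}M$, on which $D_i$ acts as $\eta_i+\xi_i$.

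Over $\overline{\mathbb K}$, flat base change for associated primes shows that its associated varieties are products $C'\times C$. Here $C'$ and $C$ are irreducible weighted cones of dimension $n-2$.

Suppose that some homomorphism $N\to M^\vee\otimes M$ has a nonzero element $s$ in its image. If an operator with leading symbol $q$ kills $s$, then $q(\eta+\xi)$ kills the leading term of $s$. The annihilator of that leading term lies in an associated prime. Thus, for some $C'$ and $C$,

$$C'+C\subset\operatorname{Char}(\mathcal Ds)\subset\operatorname{Char}N\subset-V .$$

The closure of $C'+C$ is irreducible and has dimension at most $n-2$. It contains both $C$ and $C'$, since both contain $0$. Hence $C'=C$ and $C+C\subset C$.

In characteristic zero, a nonempty algebraic set closed under addition is a linear subspace: it contains all positive integer multiples of each point, hence the line through that point. This contradicts (H). Lemma 6 completes the proof. ∎

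### 2.3 The connection

A *connection* on $M$ will mean an additive map $\nabla:M\to M\otimes T$ that commutes with every $D_i$ and satisfies

$$\nabla(as)=a\nabla s+s\otimes\delta a\qquad(a\in\mathbb K).$$

Write $\nabla s=\sum_z\nabla_zs\otimes\delta z$. For each $s$ this sum is finite. Put

$$\nabla_{x_i}=D_i-\sum_z(D_iz)\nabla_z .$$

**Lemma 8.** *Every module in Lemma 7 has a connection. For any connection on a module of codimension at least two, the operators $\nabla_{x_i},\nabla_z$ all commute, and they satisfy the Leibniz rule for $\partial_{x_i},\partial_z$.*

*Proof.* We use Atiyah's extension. On $M\oplus(M\otimes T)$, let $D_i$ act componentwise and set

$$a(s,\omega)=(as,\ a\omega+s\otimes\delta a).$$

Since $\delta$ is a derivation commuting with $D_i$, this defines a $\mathcal D$-module. It is an extension of $M$ by $M\otimes T$. By Lemma 7 it has a splitting $s\mapsto(s,\nabla s)$, and $\nabla$ is a connection.

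The curvature $\nabla^2:M\to M\otimes\bigwedge^2T$ is $\mathbb K$-linear and commutes with the $D_i$. Its target embeds in $(M\otimes T)\otimes T$, so it vanishes by Lemma 6. Thus the $\nabla_z$ commute.

Comparing coefficients in $\nabla D_i=D_i\nabla$ gives

$$[\nabla_z,D_i]=\sum_{z'}\partial_z(D_iz')\,\nabla_{z'} .$$

Hence $[\nabla_z,\nabla_{x_i}]=0$. Expanding $[D_i,D_j]=0$ then gives $[\nabla_{x_i},\nabla_{x_j}]=0$. The Leibniz rules follow from the definitions. ∎

## 3. From the connection to conservation laws

**Lemma 9.** *Characteristics of conservation laws satisfy $L^*\lambda=0$. Conversely, if $\operatorname{codim}V\ge2$, every analytic solution of $L^*\lambda=0$ on an open subset of $E$ is, near each point, such a characteristic.*

*Proof.* We use two local facts from the calculus of variations [Ol, Theorems 4.7 and 5.92]. An expression is a divergence exactly when its variational derivative vanishes. It is a variational derivative exactly when its linearization is self-adjoint.

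If $\lambda=\delta\rho/\delta y$, then $D_t\rho$ equals $\partial_t\rho+\lambda\cdot f$ modulo a spatial divergence. Its spatial variational derivative with respect to $(y,u)$ is therefore

$$(D_t\lambda+f_y^*\lambda,\ f_u^*\lambda)=-L^*\lambda .$$

This proves the first assertion. For the second, it suffices to show that a solution $\lambda$ is independent of the $u_\beta$ and has self-adjoint linearization.

Work over the function field of a connected neighbourhood, where Section 2 still applies. Write $\delta\lambda=a\,\delta y+b\,\delta u$, where $a$ is a spatial operator and $b$ is a matrix over $\mathcal D$. Let $H$ be the self-adjoint spatial operator given by the second variation of $\int\lambda\cdot f$ with $\lambda$ held fixed.

Applying $\delta$ to $L^*\lambda=0$ and comparing coefficients gives

$$\dot a+af_y+f_y^*a+H_{yy}=0, \tag{4}$$

$$f_u^*a+H_{uy}=0,\qquad af_u+(D_t+f_y^*)b+H_{yu}=0. \tag{5}$$

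Here the dot applies $D_t$ to coefficients. The highest power of $D_t$ in the last equation shows that $b=0$.

Put $c=a-a^*$. Comparing (4) and (5) with their adjoints gives

$$\dot c+cf_y+f_y^*c=0,\qquad cf_u=0,\qquad f_u^*c=0 .$$

Thus $L^*(c\,\delta y)=0$ in $T^{\ell+m}$. Lemma 6 with $W=\mathbb K$ says that $\operatorname{Hom}(N,T)=0$. Hence $c=0$. ∎

We also use the linear case of the Riquier–Janet existence theorem [Ri, Chapter VIII]. Consider a linear PDE system in finitely many variables, with coefficients in the fraction field of the analytic functions on a connected open set. Suppose finitely many linear differential expressions are independent over that field modulo the system and all its differential consequences. Then, at every point outside the zero set of some nonzero analytic function, analytic solution germs realize arbitrary values of these expressions. This follows by completing the system for an orderly ranking and prescribing finitely many nonzero parametric derivatives.

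**Proposition 10.** *Let $\operatorname{codim}V\geq2$, and let $M$ be a quotient of $N$ with a connection. Suppose $S_1\bar\lambda,\dots,S_k\bar\lambda$ are $\mathbb K$-independent in $M$, where $S_i\in\mathcal D^\ell$. Then there is $h\neq0$ such that, near each $e$ with $h(e)\ne0$, there are conservation laws whose characteristics have arbitrarily prescribed values $(S_i\lambda)(e)$.*

*Proof.* Choose a finite set $Z_0$ of coordinates such that $\nabla_z\bar\lambda=0$ for $z\notin Z_0$. By Lemma 8, the same holds for all derivatives of $\bar\lambda$ with respect to $(x,Z_0)$. On these elements,

$$D_i=\nabla_{x_i}+\sum_{z\in Z_0}(D_iz)\nabla_z .$$

This is also the chain rule for an actual function of $(x,Z_0)$. Use it to rewrite $L^*$ and the $S_i$ as operators in $\partial_x$ and $\partial_z$, $z\in Z_0$. Choose a finite set $Z_1\supset Z_0$ containing the jet arguments of $f$ and of all the resulting coefficients.

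By Lemma 8, the ring of linear differential operators in the variables $(x,Z_1)$ acts on $M$. Consider the PDE system consisting of all relations among the $\bar\lambda_a$ over this ring. It includes $\partial_z\lambda=0$ for $z\in Z_1\setminus Z_0$, and it includes the rewritten equation $L^*\lambda=0$. The rewritten $S_i\lambda$ are independent modulo this system.

Now apply the Riquier–Janet theorem and Lemma 9. ∎

**Proof of Theorem 2.** A local meromorphic function killed by all the $D_i$ is constant. To see this, suppose it depends on some $z$, and choose such a $z$ with the most $x_1$-derivatives. Its $D_1$-derivative then depends on the coordinate $D_1z$, which is impossible.

Each characteristic defines a $\mathcal D$-homomorphism from $N$ to a local function field. Homomorphisms independent over $\mathbb R$ are independent over that field, as one sees by differentiating a shortest relation with one coefficient equal to $1$. Therefore $r\le\dim N$.

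For the reverse inequality, let $N_3$ be the largest submodule of $N$ of codimension at least three. If $N=N_3$, Lemma 8 and Proposition 10 give $r\ge\dim N$.

Otherwise $M=N/N_3$ is pure of codimension two. By (2) and (H), this forces $n\ge3$. Hence $\operatorname{Char}M$ has positive dimension, and $\dim_{\mathbb K}M=\infty$. Lemma 8 and Proposition 10 applied to $M$ give $r=\infty$. ∎

## 4. Proof of Theorem 1

The integrals $I_j$ are constant along admissible trajectories near $\bar w$, by the divergence theorem. This proves necessity in (c).

If $r>0$, the preceding proof supplies a nonzero quotient $M$ with a connection. Apply Proposition 10 to a generator $\bar\lambda_a$ that is nonzero in $M$. Near each jet with $h\neq0$ we obtain a conservation law with nowhere vanishing characteristic. Its integral has nonzero differential at the reference state, so some arbitrarily close states cannot be reached. This proves (b).

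From now on $r<\infty$. We multiply $h$ by further nonzero factors as needed.

### 4.1 An approximate right inverse

By Theorem 2, $N$ has a basis $S\bar\lambda$ with $r$ elements. Expressing $\bar\lambda$ and $D_iS\bar\lambda$ in this basis gives operator identities

$$I=CS+R'L^*,\qquad (D_i-\Gamma_i)S=R_i'L^*,$$

where $C$ and $\Gamma_i$ are matrices over $\mathbb K$. Include all denominators in $h$.

Near a jet with $h\ne0$, Proposition 10 gives an $\ell\times r$ matrix $\Lambda$ of characteristics such that $\Psi=S(\Lambda)$ is invertible. Then $\Lambda=C\Psi$ and $D_i\Psi=\Gamma_i\Psi$. With $S'=\Psi^{-1}S$, the identities become

$$I=\Lambda S'+R'L^*,\qquad D_iS'=\Psi^{-1}R_i'L^* .$$

Taking adjoints, we obtain operators $G,R,R_i$ with analytic coefficients on a neighbourhood $U$ such that

$$I=G\Lambda^{\mathsf T}+LR,\qquad GD_i=LR_i. \tag{6}$$

If $N=0$, this is simply $LR=I$ on all of $U=\{h\ne0\}$. In that case the rest of this section does not need (H).

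Let $w$ be any smooth function with jets in $U$, and put $g=F[w]$. A subscript $w$ means that coefficients are evaluated along $w$ and $D_i$ is replaced by $\partial_i$. Spatial derivatives commute with this evaluation, while

$$\partial_t(a[w])=(D_ta)[w]+\sum_\alpha\frac{\partial a}{\partial y_\alpha}[w]\,\partial^\alpha g. \tag{7}$$

Suppose that $\sum_{i=0}^d\partial_i\phi_i=\Lambda[w]^{\mathsf T}g$. By (6) and (7),

$$\psi=R_wg+\sum_iR_{i,w}\phi_i\quad\text{satisfies}\quad L_w\psi=g+\mathcal E_w(g;g,\phi). \tag{8}$$

Here $\mathcal E_w$ is a differential expression, bilinear in $g$ and $(g,\phi)$, whose coefficients are analytic in a finite jet of $w$. The error is thus quadratic.

### 4.2 A Nash–Moser lemma

The following lemma is a version of the standard scheme with an approximate inverse [Ze]. We include the proof because we need its uniformity and its control of supports.

Let $\Omega$ be a compact box or a compact connected domain with smooth boundary. We work with smooth functions supported in $\Omega$, equivalently functions on $\Omega$ that are flat on $\partial\Omega$. Write $|\cdot|_s$ for the $C^s$ norm.

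**Lemma 11.** *Let $\Phi,\psi$ be continuous maps from $\mathcal B=\{|v|_a\le\varepsilon\}$ to such functions. Suppose that, for $v,v+\eta\in\mathcal B$,*

1. $|\Phi(v)|_s+|\psi(v)|_s\le C_s(1+|v|_{s+a})$ *for all $s$;*
2. $|\psi(v)|_0\le C_0|\Phi(v)|_a$;
3. $|\Phi(v+\eta)|_0\le C_0\big(|\Phi(v)|_a^2+|\eta|_a^2+|\eta+\psi(v)|_a\big)$.

*Then $\Phi$ has a zero in $\mathcal B$ if $|\Phi(0)|_0$ is small enough. The threshold depends only on $\Omega,a,\varepsilon$ and the constants $C_s$ with $s\le s_0(a)$.*

*Proof.* Seeley's extension operator [Se] gives a projection onto functions supported in $\Omega$ that is bounded in every $C^s$ norm: subtract the extension of the restriction to the exterior. For a box, do this one coordinate at a time.

Compose the projection with the usual Fourier smoothing. This gives operators $\mathcal S_\theta$ with

$$|\mathcal S_\theta v|_{s+k}\lesssim\theta^k|v|_s,\qquad |v-\mathcal S_\theta v|_s\lesssim\theta^{-k}|v|_{s+k}.$$

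Set $\theta_{j+1}=\theta_j^{3/2}$, $v_0=0$ and $v_{j+1}=v_j-\mathcal S_{\theta_j}\psi_j$, where $\psi_j=\psi(v_j)$ and $\Phi_j=\Phi(v_j)$. While the iterates stay in $\mathcal B$, hypothesis 1 gives

$$1+|v_{j+1}|_{s+a}\le c_s\theta_j^a(1+|v_j|_{s+a}).$$

Since $\theta_0\cdots\theta_{j-1}\le\theta_j^2$, enlarging $c_s$ gives

$$|\Phi_j|_s+|\psi_j|_s\le c_s^{j+1}\theta_j^{2a}. \tag{9}$$

Given $\kappa\ge1$, choose $s=s(\kappa,a)$ large and then $c=c(\kappa)$ large. Suppose that $|\Phi_j|_0\le\theta_j^{-\kappa}$ and $\theta_j\ge c^{j+1}$. Interpolation with (9), together with hypothesis 2, gives

$$|\Phi_j|_a\le\theta_j^{-0.95\kappa},\qquad|\psi_j|_a\le\theta_j^{-0.9\kappa},\qquad|\psi_j-\mathcal S_{\theta_j}\psi_j|_a\le\theta_j^{-2\kappa}.$$

Hypothesis 3 then yields

$$|\Phi_{j+1}|_0\le C\theta_j^{-1.8\kappa}\le\theta_{j+1}^{-1.1\kappa}. \tag{10}$$

First take $\kappa=1$. Choose $\theta_0$ so large that $\theta_j\ge c^{j+1}$ for all $j$ and $C\sum_j\theta_j^{-0.9}<\varepsilon$. If $|\Phi(0)|_0\le\theta_0^{-1}$, induction keeps all the iterates in $\mathcal B$.

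For every fixed $\kappa$, the condition $\theta_j\ge c(\kappa)^{j+1}$ holds for large $j$. Repeated use of (10) therefore shows that $|\Phi_j|_0$ and $|\psi_j|_0$ decay faster than every power of $\theta_j^{-1}$. Interpolating with (9), we see that $v_j$ converges in $C^\infty$ to a zero of $\Phi$. ∎

### 4.3 Correcting an approximate trajectory

If $F[w]$ is flat on $\partial\Omega$, then (7) and integration by parts give

$$\int_\Omega\Lambda[w]^{\mathsf T}F[w]=\Big(\text{flux of }(\rho_j,J_j)[w]\text{ through }\partial\Omega\Big)_{j=1}^r, \tag{11}$$

where $(\rho_j,J_j)$ denotes the $j$th conserved current.

**Proposition 12.** *Let $\bar w$ be a trajectory with $j\bar w(\Omega)\subset U$. Suppose that $W$ is close enough to $\bar w$, that $F[W]$ is flat on $\partial\Omega$, and that the fluxes (11) of $W$ vanish. Then $F[W+v]=0$ on $\Omega$ for some $v$ supported in $\Omega$. One can take $v\to0$ as $W\to\bar w$.*

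*Proof.* Put $\Phi(v)=F[W+v]$. Adding $v$ changes no jet on $\partial\Omega$. Hence $\Phi(v)$ is flat there, and by (11) the function $\Lambda[W+v]^{\mathsf T}\Phi(v)$ has integral zero.

Bogovskii's operator [Ga, §III.3] is a linear right inverse of the divergence on functions of integral zero on a bounded connected Lipschitz domain. It is bounded from $H_0^s$ to $H_0^{s+1}$ for all integers $s\geq0$. Use it to choose $\phi$ in (8), with $w=W+v$. This defines $\psi(v)$, supported in $\Omega$.

Take $a$ large and $\varepsilon$ small. Hypotheses 1 and 2 of Lemma 11 follow from the standard product and composition estimates. Hypothesis 3 follows from (8) and Taylor's formula

$$\Phi(v+\eta)=\Phi(v)-L_w\psi+L_w(\eta+\psi)+O(|\eta|_a^2).$$

Any fixed finite collection of the constants is uniform for $W$ near $\bar w$, while $\Phi(0)\to0$ as $W\to\bar w$. Lemma 11 therefore applies. The last assertion follows because $a$ can be arbitrarily large and $\varepsilon$ arbitrarily small. ∎

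**Steering.** With input $\bar u$ and state $y^i$ at time $t_i$, equation (1) determines a formal Taylor series in $t-t_i$. Its coefficients differ from those of $\bar y$ by functions that are flat on $\partial X$. Each difference tends to zero as $y^i\to\bar y(t_i)$.

Borel's construction gives an admissible $W$ with these Taylor series at both ends. For any fixed $s$, use fixed cutoffs for the terms of degree at most $s$ and sufficiently narrow cutoffs for the others. Then $|W-\bar w|_s\to0$.

The function $F[W]$ is flat on $\partial Q$. Subtracting the zero fluxes of $\bar w$, we find that the fluxes of $W$ are $I_j(t_1,y^1)-I_j(t_0,y^0)$. Proposition 12 proves steering in (c), and also (a).

**Patching.** Choose $\chi_0\in C_c^\infty(\operatorname{int}Q)$ equal to $1$ near $K_1$ and to $0$ near $K_2$. Choose regular values $0<b_0<b_1<1$. Let $\chi$ be a smooth function of $\chi_0$ that is $0$ near $\{\chi_0\le b_0\}$ and $1$ near $\{\chi_0\ge b_1\}$. Put

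$$W=\chi w_1+(1-\chi)w_2.$$

Then $F[W]$ is supported in the interior of $\{b_0\le\chi_0\le b_1\}$.

Near each boundary component of this region, $W$ equals $w_1$ or $w_2$. The currents of these trajectories are divergence-free on the whole box, so their fluxes through closed hypersurfaces vanish. Apply Proposition 12 to each of the finitely many components of the region. This completes (c).

### 4.4 Existence of trajectories

Let $h(e)\ne0$, and let $w_0$ be the Taylor polynomial of degree $s$ of the formal solution $e$. On the complex polydisc of radius $\varepsilon$ about its base point, $F[w_0]=O(\varepsilon^{s-\mu})$.

Iterate $w_{j+1}=w_j-\psi$ using (8). Take $\phi_0$ to be the primitive in $t$ of $\Lambda[w_j]^{\mathsf T}F[w_j]$ that vanishes at the base time, and take the other $\phi_i$ to be zero.

Let $e_j$ be the supremum of $|F[w_j]|$ on the polydisc of radius $\varepsilon(1+2^{-j})/2$. While the relevant jets stay in a fixed complex neighbourhood, Cauchy's estimates bound the relevant derivatives of $\psi$ on the next polydisc by $C(2^j/\varepsilon)^be_j$. They also give

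$$e_{j+1}\le C(2^j/\varepsilon)^be_j^2,$$

with $C,b$ independent of $s$ and $\varepsilon$.

Thus $E_j=C(2^{j+1}/\varepsilon)^be_j$ satisfies $E_{j+1}\le E_j^2$, and $E_0=O(\varepsilon^{s-\mu-b})$. For large $s$ and small $\varepsilon$, the iteration stays in that neighbourhood and converges to a real analytic trajectory $w=w_0+O(\varepsilon^{s-\mu-b})$.

As $\varepsilon\to0$, its derivatives of order less than $s-\mu-b$ at the base point tend to those of $e$. Since $s$ is arbitrary and $\{h\neq0\}$ is dense, (d) follows. ∎

## 5. Lax pairs and examples

**Proof of Theorem 3.** The case $N=0$ is covered by Section 4. Otherwise (2) shows that $N$ is finite-dimensional. Choose a basis $s$ and write $D_is=\Gamma_is$. Then $(\Gamma_0,\Gamma_1)$ is a Lax pair:

$$D_0\Gamma_1-D_1\Gamma_0+[\Gamma_1,\Gamma_0]=0. \tag{12}$$

On matrices with entries in $T$, put $\widehat D_i=D_i-[\Gamma_i,\cdot\,]$. These operators commute, and $\widehat D_1$ is injective, as one sees from the highest $x_1$-derivative. Applying $\delta$ to (12) gives $\widehat D_0\,\delta\Gamma_1=\widehat D_1\,\delta\Gamma_0$.

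Integrate by parts to write $\delta\Gamma_1=\widehat D_1\Theta+Y$, where $Y$ involves only $\delta y$ and the $D_t^j\delta u$, with no $x_1$-derivatives. Then

$$\widehat D_0Y=\widehat D_1(\delta\Gamma_0-\widehat D_0\Theta).$$

Suppose $D_t^j\delta u$ occurs in $Y$, with $j$ maximal. Then the left side contains $D_t^{j+1}\delta u$ but no $x_1$-derivative of it. This is impossible in the image of $\widehat D_1$. Hence $Y=\sum_a c_a\,\delta y_a$.

If $Y=0$, then $\delta\Gamma_i=\widehat D_i\Theta$ for both $i$. This says exactly that $\nabla s=\Theta s$ defines a connection on $N$. Proposition 10 gives conservation laws, and (b) follows as before.

If $Y\neq0$, choose $h$ so that, on $\{h\neq0\}$, all coefficients are analytic and some $c_a$ is nonzero. Let $X=[b_0,b_1]$. At a fixed time, solve $\partial_1\Psi=\Gamma_1[w]\Psi$ with $\Psi(b_0)=I$. Under admissible variations of $w$, the monodromy $\Psi(b_1)$ has first variation

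$$\Psi(b_1)\int_X\Psi^{-1}\Big(\sum_ac_a\,\delta y_a\Big)\Psi\,dx_1,$$

because the term $\widehat D_1\Theta$ integrates to zero. Near $\bar w$, the monodromy thus depends only on the state and has nonzero differential.

Along admissible trajectories, (12) shows that the monodromies at $t_0$ and $t_1$ differ only by fixed left and right factors. These factors are the transports along the two lateral sides of $Q$. After this normalization the monodromy is conserved, so the system is not locally controllable. ∎

**The second half of (H) cannot be dropped.** In any dimension, consider

$$\partial_ty=\partial_1u+u\times y,\qquad y,u\in\mathbb R^3 .$$

Here $V=\{\xi_0=\xi_1=0\}$ has codimension two. A characteristic satisfies $D_1\lambda=y\times\lambda$. Looking at the highest $x_1$-derivative shows that $\lambda$ depends only on $x$, and then that $\lambda=0$. So $r=0$.

However, the equation is (12) for $\mathfrak{so}(3)$. The monodromy along every $x_1$-line is conserved, and the system is not locally controllable.

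**Proof of Corollary 4.** Give $D_t$ weight two and the other $D_i$ weight one. Then $p=(\xi_0I-sA,-B)$, where $s=\sum_{i\ge1}\xi_i^2$. The classical Hautus test for $(A,B)$ gives $V\subset\{\xi_0=s=0\}$. For $d\ge3$ this set is irreducible, nonlinear and of codimension two. Hence (H) holds.

Let $\lambda$ be a characteristic, with linearization $a$. In (4), $H_{yy}=\lambda\cdot g''(y)$ has order zero. If $a$ had a nonzero leading symbol $a_0$, then (4) would give $a_0A+A^{\mathsf T}a_0=0$. This is impossible, since no two eigenvalues of $A$ sum to zero.

Thus $\lambda=\lambda(x)$ and $\lambda\cdot g''=0$. By analyticity of $g$, the characteristics are exactly the analytic solutions of

$$\partial_t\lambda+A^{\mathsf T}\Delta\lambda+g'(y_*)^{\mathsf T}\lambda=0,\qquad B^{\mathsf T}\lambda=0,\qquad C^{\mathsf T}\lambda=0 .$$

If the stated rank drops somewhere, the real or imaginary part of an exponential gives a nonzero solution. Otherwise the maximal minors of the symbol, each of which annihilates $\lambda$, generate the unit ideal, so $\lambda=0$. Apply Theorem 1. ∎

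**Scope.** Theorem 1 makes no claim at jets where $h=0$, which may include equilibria. It makes no patching claim when $r=\infty$. For $d\ge2$, I do not classify the obstructions that can occur when $V$ contains a linear subspace of codimension two.

## 6. Proof of Gromov's conjecture

We again study the adjoint module. This time we must also show that the exceptional jets have codimension greater than $n$. Inverting the adjoint, and the role of characteristic directions in Step 3, follow ideas of Gromov [G1, §2.3.8].

In this section $x=(x_1,\dots,x_n)$ are local coordinates on $M$, and multi-indices are unrestricted. Let $\mathcal R_s$ be the real polynomial ring in the variables $\varphi^a_\alpha$, where $1\le a\le q$ and $1\le|\alpha|\le s$. Put $\mathcal R=\bigcup_s\mathcal R_s$, with the free total derivatives $D_i$.

The linearization is $Lv=(\varphi_i\cdot D_jv+\varphi_j\cdot D_iv)_{ij}$. Its adjoint module $\mathcal N$ over $\mathcal R[D]$ has generators $\sigma^{ij}=\sigma^{ji}$ and relations

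$$\sum_{i,j}\big(\sigma^{ij}\varphi_{ij}+(D_i\sigma^{ij})\varphi_j\big)=0. \tag{13}$$

Let $I=\{h\in\mathcal R:h\sigma^{ij}=0\text{ for all }i,j\}$. If $h\in I$, then $h\cdot\mathrm{Id}=PL^*$ for some operator $P$. Hence $P^*\circ h^{-1}$ is a differential right inverse of $L$ wherever $h\neq0$.

### Step 1. The ideal $I$ is nonzero

Suppose $I=0$. Extend scalars to the differential field $\mathbb R\langle\varphi\rangle$, in which the $\varphi^a$ are differentially independent. The module $\mathcal N$ remains nonzero. The fraction field of its symmetric algebra is a differential field $\mathbb R\langle\varphi,\sigma\rangle$ in which $\sigma\ne0$ and (13) holds.

Now read (13) as an equation for $\varphi$. Each component $\varphi^a$ satisfies a nontrivial scalar PDE with coefficients in $\mathbb R\langle\sigma\rangle$. The field is therefore differentially algebraic over $\mathbb R\langle\sigma\rangle$.

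Differential transcendence degree is additive in towers [Ko, Chapter II, §9]. So the degree of this field over $\mathbb R$ is at most $s_n$, the number of the $\sigma^{ij}$. But it is at least $q>s_n$, a contradiction.

### Step 2. Totally characteristic jets have codimension greater than $n$

For a 2-jet and a covector $\xi$, consider the linear map

$$(\tau,\kappa)\longmapsto\Big(\tau\xi,\ \sum\tau^{ij}\varphi_{ij}+\sum\kappa^j\varphi_j\Big), \tag{14}$$

where $\tau$ is a symmetric matrix. Call a complex 2-jet *bad* if (14) is noninjective for every $\xi$. The bad jets form an algebraic set defined over $\mathbb Q$. We claim that its codimension exceeds $n$.

The non-immersive jets have codimension $q-n+1\ge n(n-1)/2+2>n$.

Fix an immersive 1-jet. The second derivatives determine an arbitrary linear map

$$\mathrm{II}:\operatorname{Sym}^2\mathbb C^n\to\mathbb C^q/\operatorname{span}(\varphi_1,\dots,\varphi_n).$$

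If the jet is bad, the kernels of the nonzero matrices in $\ker\mathrm{II}$ cover $\mathbb C^n$. Hence, for some $1\le c\le n-1$, the matrices of corank $c$ form a set of dimension at least $n-c$ in $\mathbb P(\ker\mathrm{II})$.

Put $k=n-c+1$. This set contains linearly independent $k$-tuples, and these form a family of dimension at least $k(n-c)$.

Symmetric matrices of corank $c$ have codimension $c(c+1)/2$. Vanishing on $k$ independent matrices imposes $k(q-n)$ conditions on $\mathrm{II}$. Counting pairs consisting of $\mathrm{II}$ and such a tuple, we find that the bad maps of this type have codimension at least

$$k\Big[(q-n)-\Big(s_n-1-\frac{c(c+1)}2\Big)+(n-c)\Big]\ \ge\ k\Big(\frac{c(c-1)}2+2\Big).$$

The right side is at least $(n-c+1)(c+1)\ge n+1$. This proves the claim.

### Step 3. For some $s$, the ideal $I\cap\mathcal R_s$ has height greater than $n$

Suppose not. The heights are nondecreasing, so they are eventually equal to some $c\le n$.

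For large $s$, a prime of height $c$ containing $I\cap\mathcal R_{s+1}$ is generated by its intersection with $\mathcal R_s$, because that intersection already has height at least $c$. After extension to $\mathcal R$, the finite nonempty sets of such primes therefore decrease with $s$.

Choose $\mathfrak p$ in their intersection. It is a minimal prime over $I$, it is generated in some $\mathcal R_s$, and it is nonzero by Step 1. Since $\mathfrak p\cap\mathcal R_2$ has height at most $n$, Step 2 shows that the 2-jet over the residue field of $\mathfrak p$ is not bad.

Take $s\ge1$ minimal such that $\mathfrak p$ is generated in $\mathcal R_s$. Choose $p\in\mathfrak p\cap\mathcal R_s$ outside $(\mathfrak p\cap\mathcal R_{s-1})\mathcal R_s$, of least degree in the variables of order $s$. Minimality of the degree gives $\partial p/\partial\varphi^a_\alpha\notin\mathfrak p$ for some $a$ and some $|\alpha|=s$. Put $\xi_i=D_ip$.

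*We claim that (14) is injective over the residue field of $\mathfrak p$ for this $\xi$.* Let $k_s$ be the residue field of $\mathfrak p\cap\mathcal R_s$. Modulo $\mathfrak p$, the variables of order $s+1$ are algebraically independent over $k_s$.

Suppose first that $s\ge2$. The $\xi_i$ are affine functions of those variables. Their linear parts are independent, because multiplication by the nonzero polynomial $\sum_{|\alpha|=s}(\partial p/\partial\varphi^a_\alpha)X^\alpha$ is injective on linear forms. So the $\xi_i$ are algebraically independent over $k_s$. The 2-jet is defined over $k_s$ and is not bad, which proves the claim.

Suppose next that $s=1$. Then $\xi_i=\sum_jP_j\cdot\varphi_{ij}$, where $P_j=\partial p/\partial\varphi_j$. We may assume $P_n\ne0$ over $k_1$. It suffices to find one specialization of the second derivatives for which (14) is injective.

Choose the $\varphi_{ij}$ with $i\le j<n$ so that, together with $\varphi_1,\dots,\varphi_n$, they are independent. Then choose the $\varphi_{in}$ with $i<n$, and finally $\varphi_{nn}$, so that $\xi=(0,\dots,0,1)$. This specialization makes (14) injective, and the claim is proved.

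Consequently (14) has a left inverse over the local ring $\mathcal R_{\mathfrak p}$. So does the matrix $(\varphi_1,\dots,\varphi_n)$.

Since $\mathfrak p$ is minimal over $I$, the matrix $\sigma$ is nonzero in $\mathcal N_{\mathfrak p}$ and is killed by a power of $p$. Choose $\nu\ge0$ with $p^{\nu+1}\sigma=0$ and $\tau:=p^\nu\sigma\ne0$. Differentiating gives

$$p^{\nu+1}D_i\sigma=-(\nu+1)\xi_i\tau .$$

Multiplying (13) by $p^{\nu+1}$ now gives $\sum\xi_i\tau^{ij}\varphi_j=0$, and hence $\tau\xi=0$. Multiplying (13) by $p^\nu$ gives

$$\sum\tau^{ij}\varphi_{ij}+\sum\kappa^j\varphi_j=0,\qquad \kappa^j=p^\nu\sum_iD_i\sigma^{ij}.$$

Thus (14) annihilates $(\tau,\kappa)$. Its left inverse gives $\tau=0$, a contradiction.

### Step 4. Globalization

Take $s$ as in Step 3, and let $h$ be the sum of the squares of a set of generators of $I\cap\mathcal R_s$. Then $h\in I$, and its real zero set is a finite union of submanifolds of codimension greater than $n$.

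Choose a locally finite partition of unity $\chi_\nu$ on $M$, with compact supports in coordinate charts. Let $h_\nu$ be the polynomial $h$ in the $\nu$th chart. Consider the maps $\varphi$ such that $h_\nu[\varphi]$ has no zero on $\operatorname{supp}\chi_\nu$, for every $\nu$.

This is an open condition on jets, so these maps form an open set in the strong topology. Thom's transversality theorem shows that the set is dense.

Let $R_{\nu,\varphi}$ be the right inverse in the $\nu$th chart. Then

$$g\longmapsto\sum_\nu R_{\nu,\varphi}(\chi_\nu g)$$

is a global differential right inverse of $L_\varphi$. It has finite order, and its coefficients depend smoothly on a finite jet of $\varphi$.

Gromov's implicit function theorem [G1, §2.3.2] states that a smooth differential operator with such an inverse over an open jet condition is an open map on the smooth sections satisfying that condition. This proves Theorem 5. ∎
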